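\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SLE}{SLE}

\begin{document}
\title{Valence Bond Entanglement in the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We expand the ground state of the spin-$\frac12$ Heisenberg antiferromagnetic chain in non-crossing valence bond states. We prove the prediction of Jacobsen and Saleur: the mean number of bonds leaving an interval of length $\ell$ is asymptotic to $\frac{4}{\pi^2}\log\ell$, and the generating function of this number has the Coulomb gas exponent. The bonds converge to the arc loop ensemble of the Gaussian free field. The main step is a crossing estimate for the critical $q=4$ random-cluster model at a self-dual boundary.
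\end{abstract}

\tableofcontents

\section{Introduction}

We study the ground state of the spin-$\frac12$ Heisenberg antiferromagnet $H_L=\sum_{j\in\Z/L\Z}\vec S_j\cdot\vec S_{j+1}$, with $L$ even. For a non-crossing pairing $\alpha$ of the sites, set
\[\Psi_\alpha=\bigotimes_{\{i,j\}\in\alpha,\ i\text{ odd}}\big(|\!\uparrow_i\downarrow_j\rangle-|\!\downarrow_i\uparrow_j\rangle\big).\]
These vectors form a basis of the states of total spin zero. The ground state can be normalized so that it equals $\sum_\alpha\PP_L[\alpha]\Psi_\alpha$, where $\PP_L$ is a probability measure (see Section~\ref{sub:ground}). We call the pairs of $\alpha$ bonds, and we write $N_\ell$ for the number of bonds with exactly one end in $\{1,\dots,\ell\}$. The quantity $\E_L[N_\ell]\log2$ is the valence bond entanglement entropy, introduced in~\cite{ACLM,CTW}. The simulations in~\cite{ACLM} suggested that it grows like $\frac13\log\ell$, the value expected for the von Neumann entropy.

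Jacobsen and Saleur~\cite{JS} predicted a different constant. They wrote $\PP_L$ as the law of the boundary arcs of a loop model, and treated the height function of that model as a free field. This gave $\E_L[N_\ell]\sim\frac4{\pi^2}\log\ell$, together with a power law for the generating function of $N_\ell$. See~\cite{LS} for later numerics, and~\cite{SAO} for the related inverse square law for the length of a bond. We know of no proof of these statements, even of the order $\log\ell$.

Our aim is to prove them. For $w>0$, define
\[\zeta(w)=\pi^{-2}(\arccos w)^2\quad\text{if }w\le1,\qquad \zeta(w)=-\pi^{-2}(\operatorname{arccosh}w)^2\quad\text{if }w\ge1.\]

\begin{theorem}\label{thm:main}
Fix $w>0$. As $\ell\to\infty$, uniformly in even $L\ge2\ell$,
\[\E_L[N_\ell]=\Big(\frac4{\pi^2}+o(1)\Big)\log\ell,\qquad \E_L\big[w^{N_\ell}\big]=\ell^{-2\zeta(w)+o(1)}.\]
\end{theorem}

We also identify the scaling limit of the whole pairing. The arc loop ensemble (ALE) is the family of zero level lines of the Gaussian free field (GFF) in the upper half-plane $\HH$ which join two points of $\R$, see Section~\ref{sub:gff}.

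\begin{theorem}\label{thm:ale}
As $L\to\infty$, the measures $\PP_L$ converge locally to a law $\PP$ on pairings of $\Z$. Under $\PP$, the set $\{(\delta i,\delta j): i<j,\ \{i,j\}\text{ a bond}\}$ converges in law as $\delta\to0$, vaguely on $\{x<y\}$, to the set of pairs of endpoints of the arcs of the ALE. Moreover, as $r\to\infty$ through odd integers,
\[\PP\big[\{0,r\}\text{ is a bond}\big]\sim\frac{4}{\pi^2r^2}.\]
\end{theorem}

The loop model in question is the critical random-cluster model with $q=4$, whose scaling limit was found recently. Its height function converges to the GFF in the plane~\cite{DKLM} and in domains with piecewise constant boundary data~\cite{ADHLM1}. Its loops converge to the conformal loop ensemble with $\kappa=4$~\cite{ADHLM2,OAI}. In domains, these results concern wired and free boundaries. The valence bonds see a third kind of boundary, where clusters have weight $2$ and the heights alternate between two values.

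It is noted in~\cite{ADHLM1} that such boundary data require a new mixing argument. Comparison with a free boundary does not provide one: crossing estimates up to a free boundary are known for $q<4$ and are expected to fail at $q=4$~\cite{DMT}. One has to exclude, at every scale, that the boundary spontaneously chooses between a wired and a free behaviour.

We do this in Proposition~\ref{prop:rsw}, in two steps. First, a reflection argument shows that curves do not travel far along a strip. Second, an exact identity for turning numbers converts this into a spectral gap. The identity is a form of the local relation behind the parafermionic observable at $q=4$~\cite{Smi,DST}. What matters here is that it has no boundary term for our boundary condition.

\medbreak
\noindent\textbf{Outline.} Section~\ref{sec:pre} introduces the loop model and the results that we quote. Section~\ref{sec:rsw} proves the crossing estimates at the boundary. Section~\ref{sec:conv} shows that the height function converges to the GFF and the arcs to the ALE. Section~\ref{sec:count} counts the arcs of the ALE and completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:ale}.

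\section{Preliminaries}\label{sec:pre}

Constants $c,C>0$ may change from line to line. We omit integer parts and measure diameters in the sup norm. We write $\Lambda_r(z)=z+[-r,r]^2$ and $\Lambda_r^+=[-r,r]\times[0,r]$.

\subsection{Loop model and height function}

Colour the site $(x,y)\in\Z^2$ black if $x+y$ is even and white otherwise. We call the unit squares tiles. A configuration $\omega$ places in each tile $v$ either its black diagonal ($\omega_v=1$) or its white diagonal ($\omega_v=0$). The diagonals form black and white clusters. In each tile, draw the two quarter circles which join midpoints of sides and avoid the diagonal. They form the curves of $\omega$, which separate the black clusters from the white ones. The canonical orientation of a curve has black on its left. A piece of a curve is called a strand.

A surface $S$ is either a rectangle of tiles, or a cylinder of circumference $L$ which is closed at the top by joining all black sites of the top row. Its boundary $\partial S$ consists of the four sides in the first case and of the bottom circle in the second. The midpoints of the boundary edges are called legs. Every curve is a loop or an arc joining two legs. We define
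\[\PP_S[\omega]\propto2^{\#\text{loops}}.\]

A height function takes values in $\Z+\frac12$ and changes by $\pm1$ between neighbouring sites. It is flat on a set if it equals $\frac12$ at the black sites and $-\frac12$ at the white sites of the set. On a rectangle, choose uniformly a pair $(h,\omega)$ such that $h$ is flat on $\partial S$ and constant along every diagonal of $\omega$. Then $h$ is the six-vertex height function with weights $(1,1,2)$, the law of $\omega$ is $\PP_S$, and
\begin{equation}\label{eq:bkw}
h(z)=\sigma(z)+\sum_{\text{loops }\gamma}\eps_\gamma\one\{\gamma\text{ surrounds }z\}
\end{equation}
with independent fair signs $\eps_\gamma$~\cite{BKW}. Here the label $\sigma(z)=\pm\frac12$ is the boundary height of the region cut out by the arcs which contains $z$. Given $h$ on a row or on a column, the two sides of it are independent.

A side of a rectangle is wired if its black sites are joined by black diagonals placed just outside it. On such a side we prescribe $h=\frac12$ at the black sites only. A wired domain is the inside of a circuit of diagonals of one colour.

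\subsection{From the ground state to the loop model}\label{sub:ground}

We place site $j$ of the chain at the leg $j-\frac12$ of the cylinder.

\begin{lemma}\label{lem:ground}
As the height of the cylinder tends to infinity, the law of the pairing of the legs by the arcs converges to $\PP_L$.
\end{lemma}
\begin{proof}
Rotating the spins at even sites turns $\Psi_\alpha$ into the indicator $\one_\alpha$ that each bond carries opposite spins. It turns $H_L$ into a matrix with non-positive off-diagonal entries, which commutes with the six-vertex transfer matrix $T$ with weights $(1,1,2)$~\cite{Bax}. At zero magnetization both matrices are irreducible and $T$ is aperiodic. So the ground state is the Perron--Frobenius vector of $T$. Read the spins as arrows on the legs. Orienting the curves on a cylinder of height $m$ gives $\sum_\omega2^{\#\text{loops}}\one_{\alpha(\omega)}=T^m\one_{\alpha_0}$, where $\alpha_0$ is a nearest neighbour pairing. Let $m\to\infty$ and use the linear independence of the $\one_\alpha$.
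\end{proof}

All estimates below are uniform in the height of the cylinder, so they apply to $\PP_L$.

\subsection{Crossing estimates away from the boundary}

The number of loops is the number of clusters which avoid $\partial S$. Let $x,y$ be the black corners of a tile $v$. Changing $\omega_v$ from $0$ to $1$ changes the number of loops by
\[Y_v=\one\{x\leftrightarrow y\}+\one\{x\leftrightarrow y,\text{ or both are connected to }\partial S\}-1,\]
where the connections are black and do not use $v$. Given the other tiles, $\omega_v=1$ therefore has probability $\frac13,\frac12,\frac23$ for $Y_v=-1,0,1$. This is the critical $q=4$ random-cluster model with weight $2$ for boundary clusters, as in~\cite{GP}. The two colours play symmetric roles.

Since $Y_v$ is increasing, the conditional law in a set of tiles $V$ satisfies the FKG inequality and is increasing in the configuration outside $V$. We write $\PP_V^\bullet$ and $\PP_V^\circ$ for the extreme cases, where all other tiles are black or white. We use the following theorem of~\cite{DST}.

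\medskip\noindent\textbf{(RSW)} \emph{For every $\rho$ there is $c>0$ such that, in the planar model, a rectangle with sides between $r$ and $\rho r$ is crossed in a given direction by a black path with probability at least $c$, conditionally on any configuration at distance at least $r$ from it.}
\medskip

By FKG, the same holds for circuits in annuli. In the next lemma, $\PP^\circ_{\mathcal R}$ is taken in the plane, or in the half-plane if $\mathcal R$ is a half-annulus resting on the bottom side of $S$.

\begin{lemma}\label{lem:block}
Let $T\subset\mathcal R$ be sets of tiles with $T\subset S$. Condition on the tiles of $S$ outside $T$. Suppose that the black sites shared by $T$ and $\mathcal R\setminus T$ lie in at most two of the known black clusters. Then every increasing event $E$ depending on $T$ has conditional probability at least $c\,\PP_{\mathcal R}^\circ[E]$.
\end{lemma}
\begin{proof}
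Joining the two clusters to each other and to the boundary changes all weights by a bounded factor. After this change, $Y_v$ for $v\in T$ is at least its value in the model $\PP^\circ_{\mathcal R}$, whatever the configuration in $\mathcal R\setminus T$.
\end{proof}

\begin{lemma}\label{lem:strands}
Let $Q\subset S$ be a rectangle of width $a$ and height $b$, and let $n(Q)$ be the number of strands crossing it from left to right. Conditionally on the tiles outside $Q$,
\[\PP_S[n(Q)\ge2]\le Ce^{-ca/b},\qquad\text{and}\qquad \E_S[e^{tn(Q)}]\le C(t)\quad\text{for all $t$, if }b\le10a.\]
\end{lemma}
\begin{proof}
If $n(Q)\ge2$, then for one colour, say black, the lowest and the highest crossings of $Q$ exist and are not connected in $Q$. Condition on these paths and on the tiles which are not between them. By Lemma~\ref{lem:block} and (RSW), each of $\lfloor a/3b\rfloor$ disjoint squares of side $3b$ contains a black path joining them with conditional probability at least $c$. This gives the first bound.

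Suppose that $b\le10a$. Apply the same argument to the highest crossing and to the lowest crossing of the $j$th black crossing cluster from the bottom. It shows that a further crossing cluster exists with conditional probability at most $1-c$. Hence $\E_S[e^{cn(Q)}]\le C$.

Now cut $Q$ into $M\le a$ vertical slices. A strand which crosses a slice crosses, in one of the two directions, one of $CM$ rectangles with sides of order $a/M$. So $Mn(Q)$ is at most a sum of $CM^2$ crossing numbers. These rectangles split into boundedly many disjoint families, and H\"older's inequality gives $\E_S[e^{cMn(Q)}]\le C^{M^2}$. If $M>a$, this bound is trivial. Since $M$ is arbitrary, the proof is complete.
\end{proof}

In particular, the number of strands crossing $\Lambda_{2r}(z)\setminus\Lambda_r(z)$ has all its conditional exponential moments bounded. Covering by a grid of such annuli, and using the inequalities of H\"older and Jensen, we get the following. Suppose that a set $B$ is covered by $m$ boxes of side $r$. Then the number of curves of diameter at least $r$ which meet $B$ is bounded by a variable $\mathsf n$, which depends only on the tiles within distance $r/2$ of $B$ and satisfies
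\begin{equation}\label{eq:cover}
\E_S\big[e^{t\mathsf n}\,\big|\,\text{other tiles}\big]\le e^{C(t_0)tm},\qquad0\le t\le t_0.
\end{equation}

\subsection{GFF and ALE}\label{sub:gff}

We normalize the zero-boundary GFF $\Gamma$ so that its covariance behaves like $-\log|z-w|$. The next result is proved in~\cite{ADHLM1}, and is stated in this form in~\cite[Section~2.2]{ADHLM2}.

\begin{theorem}\label{thm:wired}
Suppose that wired domains of mesh $\delta$ converge to $D$ in the Carath\'eodory sense. Then $\pi$ times the height function, with its boundary value subtracted, converges in law to the GFF in $D$ when tested against finitely many functions in $C_c^\infty(D)$.
\end{theorem}

The following description of the two-valued set $\A=\A_{-\pi/2,\pi/2}$ is taken from~\cite{ASW}, see also~\cite{AS,QW}.

\begin{theorem}\label{thm:tvs}
Let $\Gamma$ be a GFF in $\HH$. There is an almost surely unique closed connected set $\A\supset\R$ of zero area, with a label $\sigma=\pm\frac12$ on each component of $\HH\setminus\A$, such that given $(\A,\sigma)$ the distribution $\Gamma-\pi\sigma$ is a GFF in $\HH\setminus\A$. It has the following properties.
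\begin{itemize}
\item Its law is conformally invariant. The set $\A\cap\HH$ is a locally finite union of disjoint simple arcs. Each arc joins two distinct points of $\R$ and borders two components with opposite labels.
\item It is built by first drawing an $\SLE_4(-1;-1)$ from $0$ to $\infty$. The excursions of this curve from $\R$ are arcs of $\A$, and every other arc has both endpoints on the same side of $0$.
\end{itemize}
\end{theorem}

The ALE is the collection of these arcs.

\section{Crossing estimates at the boundary}\label{sec:rsw}

In this section, we prove that paths of either colour reach the boundary with uniformly positive probability. Most of the work takes place in a strip of height $2R$. Constants $C(R)$ may depend on $R$ in any way, while $c$ does not depend on $R$. Reflection positivity will remove the prefactors $C(R)$.

\subsection{Strands in a strip}

\begin{proposition}\label{prop:strand}
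In a rectangle of height $2R$, a strand crosses the block $[0,n]\times[0,2R]$ from left to right with probability at most $C(R)e^{-cn/R}$, conditionally on the tiles outside the block.
\end{proposition}
\begin{proof}
For even $j$, let $Z(j)$ count the pairs $(h,\omega)$ on the block such that $h$ is flat on the bottom and $h-j$ is flat on the top. There is no condition on the two ends.

Let $W(\omega)=2^{\#\text{loops inside the block}}$. The conditional weight of $\omega$ lies between $W(\omega)$ and $2^{2R}W(\omega)$, and $Z(0)\le2^{2R}\sum_\omega W(\omega)$. Suppose that $\omega$ has a crossing strand. Orient the loops freely and all other strands canonically, and then reverse the lowest crossing strand. This shifts the heights on the top by $\pm2$. So the probability in question is at most $C(R)(Z(2)+Z(-2))/Z(0)$.

Let $u(\eta)$ count the pairs on the lower half of the block with heights $\eta$ on the middle row, and let $\bar\eta$ be the average of $\eta$. By reflection, $Z(j)=\sum_\eta u(\eta)u(\eta-j)$. For $j=\pm2$, one of $\eta$ and $\eta-j$ has average at least $1$ in absolute value. The Cauchy--Schwarz inequality gives
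\[Z(\pm2)\le2Z(0)^{1/2}\Big(\sum_{|\bar\eta|\ge1}u(\eta)^2\Big)^{1/2}.\]
Any height profile on an end column can be joined to the flat one in $2R$ steps, by iterating $t\mapsto t-\operatorname{sign}t$. The last sum is therefore at most $C(R)Z(0)$ times the probability that $|\bar\eta|\ge1$ in the rectangle $[-2R,n+2R]\times[0,2R]$. By Lemma~\ref{lem:ld} below, this probability is at most $Ce^{-cn/R}$.
\end{proof}

\subsection{Turning numbers and mixing in a strip}

Let $S$ be a rectangle and let $e$ be the midpoint of a side of a tile. Write $\gamma_e$ for the curve through $e$, and $n_v(e)\in\{0,1,2\}$ for the number of its passages through the tile $v$. Define
\[X_e=\sum_v(2\omega_v-1)\,n_v(e).\]
This is the number of right turns minus the number of left turns of $\gamma_e$ in its canonical orientation. Thus $X_e=\pm4$ if $\gamma_e$ is a loop, and $|X_e|\le2$ if it is an arc.

\begin{lemma}\label{lem:turn}
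For every tile $v$ of $S$, the following hold.
\begin{enumerate}
\item[(i)] Given the other tiles, $(2\omega_v-1)n_v(e)$ has mean zero.
\item[(ii)] $X_e$ is increasing in $\omega_v$.
\item[(iii)] $Y_v$ is determined by the values of $X_e$ at the four sides of $v$ in the two states of $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix the other tiles. If $\gamma_e$ avoids $v$ in one state, it is the same curve in both states. So we only consider the curves through $v$. If $Y_v=0$, then two distinct arcs pass through $v$ in each state, and the two states have the same weight. If $Y_v\ne0$, then in one state a single curve passes twice. In the other state, which has twice the weight, two curves pass once each and one of them is a loop. In both cases (i) follows.

When $v$ changes from white to black, the sum of the turning numbers of the curves through $v$ increases by $4$. Write $y_1,y_2$ for the turning numbers of the curves using the two quarter circles in the white state, and $x_1,x_2$ for those in the black state. We have
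\[x_1=x_2=y_1+y_2+4\ \text{ if }Y_v=-1,\qquad y_1=y_2=x_1+x_2-4\ \text{ if }Y_v=1,\]
and $x_1+x_2=y_1+y_2+4$ if $Y_v=0$. All four numbers lie in $[-4,4]$, and they all lie in $[-2,2]$ exactly when $Y_v=0$. In each case we get $x_i\ge y_j$ for all $i,j$, which is (ii). The two displayed relations together would give $3x_1=4$. So they cannot both hold, and (iii) follows.
\end{proof}

By Perron--Frobenius, the laws of $(h,\omega)$ on $[-n,n]\times[0,2R]$ converge as $n\to\infty$. Let $\PP^{R}$ be the limit.

\begin{proposition}\label{prop:gap}
If two events of $\omega$ depend on finite sets of tiles separated by a vertical band of width $d$, then their covariance under $\PP^{R}$ is at most $Ce^{-cd/R}$ in absolute value. The constants do not depend on $R$ or on the events.
\end{proposition}
\begin{proof}
Consider $[-n-1,n+1]\times[0,2R]$ with the two extreme columns of tiles frozen. Let $\PP_n^\bullet$ and $\PP_n^\circ$ be the laws when these columns are black and white. Fix $e$. By Lemma~\ref{lem:turn}(i), only the frozen tiles contribute to the mean of $X_e$. They contribute only if $\gamma_e$ reaches them. Proposition~\ref{prop:strand} therefore gives
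\begin{equation}\label{eq:flux}
\E_n^\bullet[X_e]-\E_n^\circ[X_e]\le C(R,e)\,e^{-cn/R}.
\end{equation}

Fix a tile $v$ and an increasing coupling $\omega\le\omega'$ of $\PP_n^\circ$ and $\PP_n^\bullet$. Resample $v$ in both configurations with a common uniform variable. The result is again an increasing coupling, and each common state at $v$ is obtained with conditional probability at least $\frac13$. The variable $X_e$ is increasing and takes integer values. So, for each state forced at $v$, the probability that $X_e$ differs in the two configurations is at most three times the left side of~\eqref{eq:flux}. By Lemma~\ref{lem:turn}(iii),
\[\E_n^\bullet[\omega_v]-\E_n^\circ[\omega_v]\le\PP[Y_v(\omega)\ne Y_v(\omega')]\le C(R,v)\,e^{-cn/R}.\]
Under $\PP^{R}$, every conditional law in $[-n,n]\times[0,2R]$ lies between $\PP_n^\circ$ and $\PP_n^\bullet$. Hence a local event $E$ has covariance at most $C(R,E)e^{-cn/R}$ with any event outside this block.

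It remains to remove the prefactor. The heights on the even columns form a stationary Markov chain with finitely many states. By reflection symmetry, its transition operator $P$ is self-adjoint and non-negative. Suppose that $E$ depends on tiles to the left of column $0$, and set $f=\PP^{R}[E\mid\text{column }0]-\PP^{R}[E]$. Then $\langle f,P^kf\rangle$ is the covariance of $E$ with its mirror image in column $k$. It is thus at most $C(R,E)e^{-ck/R}$ for all $k$. So $f$ is a combination of eigenvectors with eigenvalues at most $e^{-c/R}$, and $\|P^kf\|_2\le e^{-ck/R}$. This bounds the covariance of $E$ with any event to the right of column $2k$.
\end{proof}

The proof also shows that $\PP_n^\bullet$ and $\PP_n^\circ$ converge to $\PP^{R}$. Consequently, $\PP^{R}$ is invariant under translation by one step combined with the exchange of colours.

\subsection{Half-circuits and mixing at the boundary}

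A half-circuit is a path of diagonals with both ends on the bottom boundary. In this subsection, $S$ is any surface which contains the half-boxes under consideration.

\begin{proposition}\label{prop:rsw}
There are $K,c>0$ such that, for all $r\ge1$, the half-annulus $\Lambda_{Kr}^+\setminus\Lambda_r^+$ contains a black half-circuit around $\Lambda_r^+$ with probability at least $c$, conditionally on all other tiles.
\end{proposition}
\begin{proof}
We first work under $\PP^{R}$. Let $Q$ be a block of length $3kR$, and let $Q_1,Q_2$ be its first and last thirds. Let $E_i^+$ and $E_i^-$ be the events that a canonically oriented strand crosses $Q_i$ to the right and to the left. Reflection in the middle row exchanges these events, and their intersection implies $n(Q_i)\ge2$. By Lemma~\ref{lem:strands}, each has probability at most $\frac12+Ce^{-ck}$. A strand crossing $Q$ implies $E_1^+\cap E_2^+$ or $E_1^-\cap E_2^-$. By Proposition~\ref{prop:gap}, we can fix $k$ such that this has probability at most $\frac35$.

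If no strand crosses $Q$, then one of the two colours has no horizontal crossing, so the other has a vertical crossing. By the symmetry of the colours, a block of length $4kR$ is crossed vertically by a given colour with probability at least $\frac15$.

Take three such blocks $Q_-,Q_0,Q_+$, in this order, separated by a large fixed multiple of $R$. Let $A$ be the event that $Q_-$ and $Q_+$ both have black vertical crossings. Let $B$ be the event that $Q_0'=Q_0\cap\{y\le R/2\}$ has a white vertical crossing. By Proposition~\ref{prop:gap}, $\PP^{R}[A\cap B]\ge c$.

Let $D$ be the part of $\{0\le y\le3R/2\}$ spanned by the three blocks, and let $H$ be the event that $D\cap\{y\ge R\}$ has a black horizontal crossing. Condition on the tiles of $Q_0'$, and use FKG and (RSW). This gives $\PP^{R}[A\cap H\cap B]\ge c$. On $A\cap H$, there is a black half-circuit in $D$ around $Q_0'$. Given the outermost one, the law inside it dominates $\PP_D^\bullet$. Since $B$ is decreasing, we obtain $\PP_D^\bullet[B]\ge c$.

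This bound no longer refers to the strip. By monotonicity and symmetry, in any surface and given any configuration outside $D$, a black path joins the boundary to height $R/2$ in $Q_0'$ with probability at least $c$. Take $R=2r$ and place a copy of $D$ on each side of $\Lambda_r^+$. Join the two paths by crossings at distance at least $R/4$ from the boundary. FKG and (RSW) complete the proof.
\end{proof}

\begin{corollary}\label{cor:mix}
Let $1\le r\le s$, and consider conditional laws in $\Lambda_s^+$ given the other tiles.
\begin{enumerate}
\item[(i)] With probability at least $1-C(r/s)^c$, there is a half-circuit of a given colour around $\Lambda_r^+$.
\item[(ii)] Any two such laws can be coupled so that, with probability at least $1-C(r/s)^c$, they have a common half-circuit around $\Lambda_r^+$ and agree inside it.
\item[(iii)] If $s\ge Kr$, the probabilities that two such laws give to an event in $\Lambda_r^+$ differ by a factor of at most $C$.
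\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply Proposition~\ref{prop:rsw} in successive half-annuli. For (ii), couple each law increasingly with $\PP^\bullet=\PP^\bullet_{\Lambda_s^+}$, revealing the tiles from the outside until the smaller configuration shows a black half-circuit. The conditional laws inside it coincide.

For (iii), let $\mu$ be one of the laws and let $\PP^\circ=\PP^\circ_{\Lambda_s^+}$. The density of $\mu$ with respect to $\PP^\circ$ on $\Lambda_r^+$ is increasing. So it suffices to bound it on the events $E^\bullet$ and $E^\circ$ that $\Lambda_r^+$ is all black or all white. Given $E^\bullet$, a white half-circuit surrounds $\Lambda_r^+$ with probability at least $c$. Given the outermost one, $E^\bullet$ has probability at most $\PP^\circ[E^\bullet]$. Hence $c\,\mu[E^\bullet]\le\PP^\circ[E^\bullet]$. Symmetrically, $c\,\PP^\circ[E^\circ]\le\PP^\bullet[E^\circ]\le\mu[E^\circ]$.
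\end{proof}

By (ii), the laws on large rectangles and on large cylinders converge locally to one measure $\PP$ on the half-plane. It is invariant under translation by one step combined with the exchange of colours. By (i), all its curves are finite, and we define $h$ by~\eqref{eq:bkw}. With Lemma~\ref{lem:ground}, this proves the first assertion of Theorem~\ref{thm:ale}.

\subsection{A technical lemma}

The following estimate was used in Proposition~\ref{prop:strand}. Its proof relies only on Section~\ref{sec:pre}.

\begin{lemma}\label{lem:ld}
In the rectangle $S=[-2R,n+2R]\times[0,2R]$, the average $\bar h$ of $h(x,R)$ over $0\le x\le n$ satisfies $\PP_S[|\bar h|\ge1]\le Ce^{-cn/R}$.
\end{lemma}
\begin{proof}
Let $a_\gamma$ be the number of these sites surrounded by the loop $\gamma$, and set $\Sigma=\sum_\gamma\eps_\gamma a_\gamma$. Since $|\sigma|=\frac12$, the event implies $|\Sigma|\ge n/2$. We choose $k$ large and then $\theta$ small, and put $t=\theta/R$. We may assume that $n\ge6kR$. We have $\E_S[e^{t\Sigma}\mid\omega]=\prod_\gamma\cosh(ta_\gamma)$.

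Call a loop long if its diameter exceeds $3kR$. Cut the strip into blocks $Q_j$ of length $kR$. A long loop which surrounds a site crosses a block within distance $2kR$ of that site, and it does so with at least two strands. Hence
\[\sum_{\gamma\text{ long}}\log\cosh(ta_\gamma)\le t\sum_{\gamma\text{ long}}a_\gamma\le Ck\theta\sum_jn(Q_j)\one\{n(Q_j)\ge2\}=:U.\]
By Lemma~\ref{lem:strands} and Cauchy--Schwarz, each block contributes a conditional factor of at most $1+Ck\theta e^{-ck}$ to $\E_S[e^{2U}]$. So $\E_S[e^{2U}]\le\exp(C\theta e^{-ck}n/R)$.

For $2^i\le6kR$, let $m_i$ be the number of loops with $a_\gamma>0$ and diameter in $(2^{i-1},2^i]$. Each of them has $\log\cosh(ta_\gamma)\le2t^24^i$. By~\eqref{eq:cover}, $\E_S[e^{um_i}]\le\exp(Cun2^{-i})$ for $0\le u\le1$. Apply H\"older's inequality with weight $\frac12$ for $U$, and with weights $p_i=c(k)(2^i/R)^{1/2}$ summing to at most $\frac12$. For small $\theta$, all the numbers $u_i=2t^24^i/p_i$ are at most $1$. We obtain
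\[\log\E_S[e^{t\Sigma}]\le C\theta e^{-ck}\frac nR+C\sum_it^22^in\le\big(Ce^{-ck}+Ck\theta\big)\frac{\theta n}{R}\le\frac{\theta n}{4R}.\]
Markov's inequality and the symmetry of $\Sigma$ finish the proof.
\end{proof}

\section{Convergence to the arc loop ensemble}\label{sec:conv}

In this section, we work under $\PP$ and rescale the lattice by $\delta$. We write $h^\delta$ and $\sigma^\delta$ for the rescaled height function and label. We first show that $\pi h^\delta$ converges to the GFF, and then identify the limit of the arcs through Theorem~\ref{thm:tvs}. The use of reflection and Cauchy--Schwarz in the first part is adapted from~\cite{ADHLM1}. The second part follows the treatment of outermost loops in~\cite{ADHLM2}. Three technical lemmas are postponed to Section~\ref{sub:tech}.

\subsection{Convergence of the height function}

Let $\mathcal L(z,w)$ be the number of loops surrounding both $z$ and $w$. By~\eqref{eq:bkw},
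\[\Cov(h(z),h(w))=\Cov(\sigma(z),\sigma(w))+\E[\mathcal L(z,w)].\]

\begin{lemma}\label{lem:cov}
Let $z,w$ be sites at height at most $y$, where $y\ge1$, and set $d=\max(1,|z-w|)$. Then
\[|\Cov(\sigma(z),\sigma(w))|+\|\mathcal L(z,w)\|_2\le C\big(1+\log^+(y/d)\big)\min(1,y/d)^c.\]
\end{lemma}
\begin{proof}
By~\eqref{eq:cover}, the number of loops around $z$ with diameter in $[s,2s]$ has bounded moments. It vanishes if a half-circuit of size at most $s/4$ surrounds $z$. By Corollary~\ref{cor:mix}(i), its $L^2$ norm is at most $C\min(1,y/s)^c$. Sum over dyadic $s\ge d/4$.

For $d\ge100y$, set $s=\sqrt{yd}$. Except with probability $C(y/d)^c$, half-circuits of size at most $s$ surround $z$ and $w$. The two labels are then determined inside these half-circuits. Corollary~\ref{cor:mix}(ii) bounds the covariance.
\end{proof}

\begin{proposition}\label{prop:gff}
The field $\pi h^\delta$ converges in law in $H^{-2}_{\mathrm{loc}}(\HH)$ to the GFF in $\HH$.
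\end{proposition}
\begin{proof}
Tightness follows from Lemma~\ref{lem:cov}. Since $\E[\sigma(z+1)]=-\E[\sigma(z)]$, the mean of $h^\delta$ tends to zero as a distribution.

\emph{Step 1: the Laplacian.} Fix $f\in C_c^\infty(\HH)$ and set
\[F=e^{i\pi h^\delta(\Delta f)},\qquad a=\E\big[e^{i\Gamma(\Delta f)}\big].\]
We show that $\E[F]\to a$. By Corollary~\ref{cor:mix}(ii), it suffices to prove this in any large macroscopic half-box with three wired sides.

Cut the half-box along a row at macroscopic height $\eps$, below the support of $f$. Let $u(\eta)$ and $v(\eta)$ count the pairs $(h,\omega)$ in the lower and upper parts with heights $\eta$ on this row. Let $v_F$ be defined like $v$, with the weight $F-a$. Then
\[|\E[F]-a|=\frac{|\langle u,v_F\rangle|}{\langle u,v\rangle}\le\frac{\|u\|\,\|v\|}{\langle u,v\rangle}\cdot\frac{\|v_F\|}{\|v\|}.\]
The square of the last ratio is $\E[(F-a)\overline{(F^*-a)}]$ in the wired rectangle obtained by doubling the upper part, where $F^*$ is the mirror image of $F$. The Laplacian of a GFF is independent on disjoint sets. So this expectation tends to zero by Theorem~\ref{thm:wired}.

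It remains to bound the first ratio. The numbers $\langle u,u\rangle$, $\langle u,v\rangle$, $\langle v,v\rangle$ are the partition functions of three rectangles with wired vertical sides. Let $A$ be the event that the two rows of tiles along the cut are all white, and let $p_{uu},p_{uv},p_{vv}$ be its three probabilities. On $A$, only the central white cluster meets both parts, so the count factorizes up to a factor $2$. Hence
\[\frac{\|u\|^2\|v\|^2}{\langle u,v\rangle^2}\le C\,\frac{p_{uv}^2}{p_{uu}p_{vv}}.\]
Let $p_0$ be the probability of $A$ in the band within distance $\eps/2$ of the cut, with all four sides wired. By monotonicity, each of the three probabilities is at least $p_0$. Given $A$, Lemma~\ref{lem:block} and (RSW) produce black crossings of the band between the wired sides, above and below the cut, with probability at least $c$. Given the outermost such crossings, $A$ has probability at most $p_0$. So each of the three probabilities is at most $p_0/c$, and the first ratio is bounded.

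\emph{Step 2: the harmonic part.} Let $\Phi$ be a subsequential limit of $\pi h^\delta$. By Step 1, $\Delta\Phi$ has the law of $\Delta\Gamma$. A GFF is a function of its Laplacian, so $\Phi=\Gamma+\mathfrak h$ with $\Gamma$ a GFF and $\mathfrak h$ a random harmonic function.

Let $g_z$ be a radial bump of mass one, rescaled to have support in $B(z,\Im z/2)$. Then $\mathfrak h(z)=\Phi(g_z)-\Gamma(g_z)$. Lemma~\ref{lem:cov} shows that $\mathfrak h(z)$ is bounded in $L^2(\PP)$. So for $0<y<\Im z$ we have the Poisson formula
\[\mathfrak h(z)=\int P_{\Im z-y}(\Re z-x)\big(\Phi(g_{x+iy})-\Gamma(g_{x+iy})\big)\,dx.\]
For both $\Gamma$ and, in the limit, $h^\delta$, the covariance at $g_{x+iy}$ and $g_{x'+iy}$ is at most $C\min(1,y/|x-x'|)^c$ in absolute value. By Fatou's lemma and dominated convergence, the right side tends to zero in $L^2$ as $y\to0$. Hence $\mathfrak h=0$.
\end{proof}

\subsection{Convergence of the arcs}

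By Lemma~\ref{lem:strands} in successive dyadic annuli, $k$ strands cross an annulus of radii $r<s/4$ with probability at most $(r/s)^{ck-C}$. So the rescaled arcs are tight as curves~\cite{AB}. The number of arcs of diameter at least $\eps$ which meet a bounded set is tight by~\eqref{eq:cover}, and their diameters are tight by Corollary~\ref{cor:mix}(i). Along a subsequence, we may therefore assume that these finite lists of curves converge almost surely for every $\eps$, together with the labels of rational points. Let $A$ be the union of $\R$ and the limit curves.

\begin{proposition}\label{prop:arcs}
The set $A$ has the law of $\A$. Almost surely, the limit curves with distinct endpoints, counted with multiplicity, are in bijection with the arcs of $A$. Corresponding curves have the same trace and the same endpoints.
\end{proposition}
\begin{proof}
The set $A$ is closed and connected. By (RSW), it comes within distance $\eta$ of $z\in\HH$ with probability at most $C(\eta/\Im z)^c$, so it has zero area. The components of $\HH\setminus A$ are bounded, since half-circuits of both colours force arcs around any bounded set. The label $\sigma^\delta$ converges to a constant $\sigma=\pm\frac12$ on each component.

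Given the arcs, the tiles which they do not visit form wired domains. The field $h^\delta-\sigma^\delta$ is the sum of independent centred height functions in these domains. The domain containing a point $z\notin A$ converges, seen from $z$, to the component of $z$ in the Carath\'eodory sense.

Fix $f\in C_c^\infty(\HH)$. Let $\chi$ be a smooth cutoff which vanishes within distance $\eta$ of $A$ and equals one beyond distance $2\eta$. The support of $f\chi$ meets finitely many components. By Lemma~\ref{lem:neck}, the conditional law of $\pi(h^\delta-\sigma^\delta)(f\chi)$ converges to that given by the GFF in $\HH\setminus A$. The remainder $(h^\delta-\sigma^\delta)(f-f\chi)$ has second moment at most
\[\iint|f(z)f(w)|\,\PP[\dist(z,A)\le2\eta]^{1/2}\,\|\mathcal L(z/\delta,w/\delta)\|_2\,dz\,dw.\]
By Lemma~\ref{lem:cov}, this tends to zero with $\eta$, uniformly in $\delta$. With Proposition~\ref{prop:gff}, we obtain in the limit a GFF $\Gamma$ such that, given $(A,\sigma)$, the field $\Gamma-\pi\sigma$ is a GFF in $\HH\setminus A$. Theorem~\ref{thm:tvs} gives $A=\A$.

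By Lemma~\ref{lem:touch}, a limit curve started at either of its endpoints $x$ is constant after its first visit to $\R\setminus\{x\}$. Each excursion of the curve from $\R$ stays in a single arc of $A$. So if the two endpoints are distinct, the trace is exactly one arc of $A$, with the same endpoints. If they coincide, the trace is a union of proper initial segments of arcs of $A$, and it separates no two points.

Let $a$ be an arc of $A$. Take rational points $z_\pm$ in the two components which border it, with $\dist(z_\pm,a)<\Im z_\pm/2$. Their labels differ, so some lattice arc separates them for small $\delta$. Its limit also separates them, and therefore has trace $a$.

Finally, suppose that two distinct lattice arcs converge to curves with trace $a$. Both separate $z_+$ from $z_-$, so one of them, $\gamma'$, separates the other, $\gamma$, from $z_+$. The cluster bordering $\gamma$ on the side of $z_+$ lies between $\gamma$ and $\gamma'$. For every $\eta>0$ and all small $\delta$, it therefore misses $B(z_+,\dist(z_+,\gamma)-\eta)$. By Lemma~\ref{lem:double}, this has probability zero.
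\end{proof}

\subsection{Technical lemmas}\label{sub:tech}

\begin{lemma}\label{lem:neck}
Suppose that uniformly bounded wired domains $D_\delta$, seen from points $z_1,\dots,z_k$, converge to disjoint domains $U_1,\dots,U_k$. Then the limits in Theorem~\ref{thm:wired} hold jointly, with independent fields.
\end{lemma}
\begin{proof}
Fix connected compact sets $K_i\subset U_i$ containing $z_i$. Map $D_\delta$ conformally onto the unit disc with $z_i\mapsto0$. For $j\ne i$, the image of $K_j$ has diameter $o(1)$ and approaches the circle. By Wolff's lemma~\cite[Chapter~2]{Pom}, a crosscut of $D_\delta$ of diameter $o(1)$ separates $K_i$ from $K_j$. We may draw it along sides of tiles.

Reveal the loops which meet these crosscuts, together with their interiors. By Lemma~\ref{lem:block} in successive annuli, they all have diameter $o(1)$ with probability tending to one. The remaining tiles form wired domains with the original boundary height. The sets $K_i$ lie in different ones, and these still converge to the $U_i$. Apply Theorem~\ref{thm:wired} in each of them.
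\end{proof}

\begin{lemma}\label{lem:touch}
Fix a bounded interval $I$ and $\eps>0$, and let $\delta<\eta<\eps'$. Consider the event that the arc from some leg $x\in I$ enters $F_x=\{z:|\Re z-x|\ge\eps,\ \Im z\le\eta\}$, and later moves to distance $\eps'$ from its first entry point. It has probability at most $C(I,\eps)(\eta/\eps')^c$.
\end{lemma}
\begin{proof}
Fix $x$ and reveal its arc up to the first entry in $F_x$. The vertical segment from the tip to $\R$ lies in $F_x$, so it forms a crosscut of $\HH$ together with the revealed path. One of the two resulting domains borders the black side of the path, and the other borders its white side.

Take a half-annulus as in Proposition~\ref{prop:rsw} which surrounds the segment. To cross it, the rest of the arc must cross it inside one of the two domains. By Lemma~\ref{lem:block} and Proposition~\ref{prop:rsw}, with conditional probability at least $c$ the first domain is blocked by the trace of a black half-circuit and the second by that of a white one. Using $c\log(\eps'/\eta)$ disjoint half-annuli, the conditional probability of moving to distance $\eps'$ is at most $C(\eta/\eps')^c$. Sum over $x$. The expected number of legs in $I$ whose arc enters $F_x$ is bounded by~\eqref{eq:cover}.
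\end{proof}

\begin{lemma}\label{lem:double}
Fix $z\in\HH$, and let $\delta<\eta<\rho<\Im z/2$. Consider the event that some arc $\gamma$ has $\rho\le\dist(z,\gamma)\le\Im z/2$, and that the cluster bordering $\gamma$ on the side of $z$ misses $B(z,\dist(z,\gamma)-\eta)$. It has probability at most $C(\eta/\rho)^c$.
\end{lemma}
\begin{proof}
Condition on the arc $\gamma$ from a given leg, and let $p$ be a point of $\gamma$ closest to $z$. Say that the side of $\gamma$ facing $z$ is black. Consider the dyadic annuli around $p$ with radii between $\eta$ and $\rho/2$. By Lemma~\ref{lem:block} and (RSW), each of them contains, with conditional probability at least $c$, a black path from that side of $\gamma$ to the segment $[z,p]$. Such a path meets $B(z,\dist(z,\gamma)-\eta)$. Sum over the legs. The expected number of arcs meeting $B(z,\Im z/2)$ is bounded by~\eqref{eq:cover}.
\end{proof}

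\section{Counting the bonds}\label{sec:count}

In this section, we count the arcs of the ALE which surround a boundary point, and then return to the lattice.

\subsection{Arcs of the ALE around a point}

We say that an arc surrounds $0$ if it has one endpoint on each side of $0$. For such an arc $a$, map the unbounded component of $\HH\setminus a$ conformally onto $\HH$, normalized at infinity. Let $D(a)$ be the length of the image of $a$. This quantity is homogeneous of degree one and is comparable to the diameter of $a$. Let $\mathcal N_t$ be the number of arcs of the ALE surrounding $0$ with $\log D(a)\in[0,t]$.

\begin{lemma}\label{lem:ale}
For all $w,t>0$, we have $\big|\log\E[w^{\mathcal N_t}]+\zeta(w)t\big|\le|\log w|$. The pairs of endpoints $x<y$ of the arcs of the ALE have intensity $\frac{2}{\pi^2}(y-x)^{-2}\,dx\,dy$.
\end{lemma}
\begin{proof}
Consider the $\SLE_4(-1;-1)$ of Theorem~\ref{thm:tvs}, with driving function $W$ and force points $V^-\le W\le V^+$:
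\[dW=2\,dB-\frac{du}{W-V^-}-\frac{du}{W-V^+},\qquad dV^\pm=\frac{2\,du}{V^\pm-W}.\]
Set $D=V^+-V^-$, $Z=(2W-V^+-V^-)/D$ and $s=\log D$. Then $d(ZD)=4\,dB$ and $ds=8\,du/(D^2(1-Z^2))$. In the time $s$, we get
\[dZ=\sqrt{2(1-Z^2)}\,d\tilde B-Z\,ds.\]
Hence $Z=\cos\Theta$, where $\Theta$ is a reflected Brownian motion on $[0,\pi]$ with generator $\partial_\theta^2$. The curve touches the two half-lines when $\Theta$ is $0$ and $\pi$. So the arcs surrounding $0$ correspond to the passages of $\Theta$ from one end of $[0,\pi]$ to the other. The passage corresponding to $a$ is completed at time $s=\log D(a)$.

Let $\theta_s$ be the distance from $\Theta_s$ to the end visited last, and write $\zeta=\zeta(w)$. Since $\cos(\pi\sqrt\zeta)=w$, the process $w^{\mathcal N_s}e^{\zeta s}\cos(\sqrt\zeta\,\theta_s)$ is continuous, and it is a martingale by It\^o's formula. The cosine lies between $w$ and $1$, which gives the first assertion.

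Letting $w\to1$ gives $\E[\mathcal N_t]=\frac2{\pi^2}t+O(1)$. By invariance under translations and dilations, the intensity of the endpoints is $c_0(y-x)^{-2}dx\,dy$ for some $c_0$. The mean number of arcs surrounding $0$ with $\log(y-x)\in[0,t]$ is then $c_0t$. By scale invariance and Fubini's theorem, this mean is unchanged if $y-x$ is replaced by another positive homogeneous function of degree one, such as $D$. So $c_0=2/\pi^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ale}}

\begin{proof}
The existence of $\PP$ was shown after Corollary~\ref{cor:mix}, and the scaling limit is Proposition~\ref{prop:arcs}. Let $p(r)$ be the probability that two given legs at distance $r$ are paired. It vanishes for even $r$. By~\eqref{eq:cover}, the number of bonds with left end in $[0,R]$ and length in $[aR,bR]$ is uniformly integrable. So Lemma~\ref{lem:ale} gives
\begin{equation}\label{eq:avg}
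R\sum_{aR\le r\le bR}p(r)\longrightarrow\frac2{\pi^2}\Big(\frac1a-\frac1b\Big),\qquad0<a<b.
\end{equation}

We next show that $p$ is non-increasing on odd integers. In $[-n,n]\times[0,n]$, take legs $-x<0<y$ with $y-x$ even. Reverse the steps of the flat boundary data at these two legs. The pairs $(h,\omega)$ for the new data correspond exactly to the old pairs in which the two legs are joined by an arc. Cutting along column $0$, their number is $\langle u_x,u_y\rangle$, where $u_x$ counts the pairs in the left half with the step at $-x$ reversed.

By Cauchy--Schwarz, and letting $n\to\infty$, we get $p(x+y)^2\le p(2x)p(2y)$. Taking $y=x+2$ shows that $p$ is log-convex on odd integers. Since it is summable, it is non-increasing. Letting $a,b\to1$ in~\eqref{eq:avg} now gives $r^2p(r)\to4/\pi^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Set $\psi(t)=-\zeta(e^t)$. For random variables $U,V$ and conjugate exponents $p,q$, H\"older's inequality gives
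\begin{equation}\label{eq:holder}
\log\E[e^{tU}]\le\tfrac1p\log\E[e^{ptV}]+\tfrac1q\log\E[e^{q|t||U-V|}].
\end{equation}
We use this in both directions, finally letting $p\downarrow1$. Since $\psi$ is continuous, it allows us to ignore errors whose exponential moments are all negligible on the logarithmic scale.

Let $K\ge2$ be as in Corollary~\ref{cor:mix} and let $M$ be large. Let $\mathcal X_M$ be the number of arcs of the ALE which surround $0$ and lie in $\Lambda^+_{M/K}\setminus\Lambda_1^+$. The difference $|\mathcal X_M-\mathcal N_{\log M}|$ is at most the number of arcs surrounding $0$ which meet one of two half-annuli of bounded ratio, at scales $1$ and $M$. By~\eqref{eq:cover} and Proposition~\ref{prop:arcs}, its exponential moments are bounded uniformly in $M$. Lemma~\ref{lem:ale} and~\eqref{eq:holder} give
\begin{equation}\label{eq:XM}
\log\E[e^{t\mathcal X_M}]=(\psi(t)+o(1))\log M,\qquad M\to\infty.
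\end{equation}

On the cylinder, let $J$ be the largest integer with $M^J\le\ell/10$. For $0\le j<J$, let $X_j$ be the number of arcs which surround $0$ and lie in $\Lambda^+_{M^{j+1}/K}\setminus\Lambda^+_{M^j}$. Define $X_j'$ in the same way around the point $\ell$, and set $X=\sum_j(X_j+X_j')$. The two families of half-annuli are disjoint because $L\ge2\ell$. Conditioning from the outside inwards and using Corollary~\ref{cor:mix}(iii), we get
\[\log\E_L[e^{tX}]=2\sum_{j<J}\log\E[e^{tX_j}]+O(J),\]
where the implied constant does not depend on $M$. By Proposition~\ref{prop:arcs} and~\eqref{eq:cover}, $\E[e^{tX_j}]\to\E[e^{t\mathcal X_M}]$ as $j\to\infty$. Here we use that, by scale invariance, an arc of the ALE is almost surely not tangent to the boundary of a given half-box. With~\eqref{eq:XM}, this shows that $\log\E_L[e^{tX}]/\log\ell$ tends to $2\psi(t)$ when $\ell\to\infty$ and then $M\to\infty$.

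Every arc counted by $X$ is counted by $N_\ell$. Consider an arc counted by $N_\ell$ but not by $X$. If its diameter is less than $M^J/K$, it surrounds $0$ or $\ell$. Around that point, it then meets $\Lambda_1^+$ or some $\Lambda^+_{M^j}\setminus\Lambda^+_{M^j/K}$, and in the latter case its diameter is at least $M^j/K$. Otherwise, it has diameter at least $M^J/K$ and has a leg in $[0,\ell]$. We apply~\eqref{eq:cover} to each of these sets. For different $j$, the bounding variables depend on disjoint sets of tiles. Hence, for every $t>0$,
\[\log\E_L[e^{t(N_\ell-X)}]\le C(t)J+C(t,M).\]
As $J\le\log\ell/\log M$, this is negligible in the same double limit. By~\eqref{eq:holder},
\[\frac{\log\E_L[e^{tN_\ell}]}{\log\ell}\longrightarrow2\psi(t)\qquad\text{for all }t\in\R,\]
uniformly in $L\ge2\ell$. This is the second formula of the theorem. The functions on the left are convex in $t$, and $\psi$ is differentiable at $0$ with $\psi'(0)=2/\pi^2$. So their derivatives at $0$ converge to $4/\pi^2$, which is the first formula.
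\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99, 1999.
\bibitem{ACLM} F. Alet, S. Capponi, N. Laflorencie and M. Mambrini. Valence bond entanglement entropy. \emph{Phys. Rev. Lett.} 99, 2007.
\bibitem{AS} J. Aru and A. Sep\'ulveda. Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. \emph{Electron. J. Probab.} 23, 2018.
\bibitem{ASW} J. Aru, A. Sep\'ulveda and W. Werner. On bounded-type thin local sets of the two-dimensional Gaussian free field. \emph{J. Inst. Math. Jussieu} 18, 2019.
\bibitem{ADHLM1} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.
\bibitem{ADHLM2} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.
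\bibitem{Bax} R. J. Baxter. \emph{Exactly Solved Models in Statistical Mechanics}. Academic Press, 1982.
\bibitem{BKW} R. J. Baxter, S. B. Kelland and F. Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A} 9, 1976.
\bibitem{CTW} R. W. Chhajlany, P. Tomczak and A. W\'ojcik. Topological estimator of block entanglement for Heisenberg antiferromagnets. \emph{Phys. Rev. Lett.} 99, 2007.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
\bibitem{DMT} H. Duminil-Copin, I. Manolescu and V. Tassion. Planar random-cluster model: fractal properties of the critical phase. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.
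\bibitem{GP} A. Glazman and R. Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28, 2023.
\bibitem{JS} J. L. Jacobsen and H. Saleur. Exact valence bond entanglement entropy and probability distribution in the XXX spin chain and the Potts model. \emph{Phys. Rev. Lett.} 100, 2008.
\bibitem{LS} Y.-C. Lin and A. W. Sandvik. Definitions of entanglement entropy of spin systems in the valence-bond basis. arXiv:1005.0821.
\bibitem{OAI} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.
\bibitem{Pom} Ch. Pommerenke. \emph{Boundary Behaviour of Conformal Maps}. Springer, 1992.
\bibitem{QW} W. Qian and W. Werner. Coupling the Gaussian free fields with free and with zero boundary conditions via common level lines. \emph{Comm. Math. Phys.} 361, 2018.
\bibitem{SAO} D. Schwandt, F. Alet and M. Oshikawa. Valence bond distribution and correlation in bipartite Heisenberg antiferromagnets. arXiv:1311.3975.
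\bibitem{Smi} S. Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172, 2010.
\end{thebibliography}
\end{document}
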